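\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{teor}{Theorem}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\vare}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The Coulomb gas in a log-correlated potential]
{The Kosterlitz--Thouless phase of the Coulomb gas\\ in a log-correlated random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

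\begin{abstract}
We prove that the dilute two-dimensional Coulomb gas in a quenched Gaussian free field confines test charges throughout the region of the phase diagram predicted by Nattermann, Scheidl, Korshunov and Li [{\it J. Phys. I France} {\bf 5} (1995)] and by Carpentier and Le Doussal. This gas describes the vortices of the XY model with random phase shifts. The region reaches arbitrarily low temperatures, where it is bounded by the value $\sigma=\pi/8$ of the disorder that comes from the maximum of the free field. In particular, there is no reentrant transition in the dilute limit. The proof exchanges neutral clusters between two replicas and applies the Pr\'ekopa--Leindler inequality to the disorder. Its main ingredient is a bound on the polarizability of separated clusters that is uniform in the external field.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

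The two-dimensional Coulomb gas in a log-correlated random potential describes the vortices of planar magnets and of Josephson arrays with random phase shifts \cite{RSN,NSKL}. It is also one of the problems that led physicists from branching Brownian motion to the extremes of general log-correlated fields \cite{CLD1,CLD2}. The model is defined as follows.

A {\it flow} is a square-summable antisymmetric function $J$ on the oriented edges of $\Z^2$. We write $\ip{\cdot}{\cdot}$ and $|\cdot|$ for the scalar product and the norm of flows, each edge being counted once, and we set
\[
\dv J(x)\equiv\frac1{2\pi}\sum_{y\sim x}J(x,y).
\]
A finitely supported $\rho:\Z^2\to\R$ is {\it neutral} if $\sum_x\rho(x)=0$. Its electric field $Q_\rho$ is the flow of least norm with divergence $\rho$, and its Coulomb energy is $\En(\rho)\equiv\frac12|Q_\rho|^2$. The map $\rho\mapsto Q_\rho$ is linear, and
\begin{equation}\label{dipole}
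\En(\1_x-\1_y)=2\pi\ln|x-y|+O(1),\qquad x\ne y.
\end{equation}
The disorder consists of independent centered Gaussian variables $A(e)$ of variance $\sigma\ge0$, one for each edge. Thus $\rho\mapsto\ip{A}{Q_\rho}$ is a Gaussian free field, with variance $2\sigma\En(\rho)$. Given a finite $\Lambda\subset\Z^2$, let $\mathcal Q_\Lambda$ be the set of neutral integer-valued functions supported in $\Lambda$. The Hamiltonian and the partition function at temperature $T>0$ are
\begin{equation}\label{model}
H_A(q)\equiv\En(q)-\ip{A}{Q_q}+E_c\sum_xq(x)^2,\qquad Z(A)\equiv\sum_{q\in\mathcal Q_\Lambda}e^{-H_A(q)/T}.
\end{equation}
Here $E_c\ge0$ is the {\it core energy}. For $E_c=0$ this is the vortex part of the Villain model on the dual lattice with phase shifts $A$, see \cite[Section 2.1]{CLD1}. Large $E_c$ makes the gas dilute.

The phases of the gas are distinguished by their response to test charges. Let $\xi\equiv\eta(\1_x-\1_y)$ with $\eta\in\R$. Replacing $\En(q)$ by $\En(q+\xi)$ in \eqref{model} changes the free energy by
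\begin{equation}\label{defF}
F(\xi)\equiv\En(\xi)-T\ln\frac{Z(A-Q_\xi)}{Z(A)}.
\end{equation}
(We leave out the direct coupling of $\xi$ to the disorder, which would only add the centered Gaussian variable $-\ip{A}{Q_\xi}$.) In a plasma the test charges are screened, and $F(\xi)$ is expected to stay bounded as $|x-y|\to\infty$. In the {\it Kosterlitz--Thouless phase} \cite{KT} they are confined: $F(\xi)$ grows logarithmically, so that the fractional charge correlation $e^{-F(\xi)/T}$ decays like a power.

The expected phase diagram is read off from a single vortex in a box of side $N$. The vortex costs an energy $\pi\ln N$. It gains the maximum of the random potential, which is $\sqrt{8\pi\sigma}\ln N$ to leading order \cite{BDG}. The two balance at $\sigma=\pi/8$. At positive temperature the maximum is replaced by the free energy of a log-correlated landscape, which freezes as it does for branching Brownian motion \cite{DS,CLD2}. Set
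\begin{equation}\label{theta}
\theta\equiv\min\Big\{\frac1T,\frac1{2\sigma}\Big\},\qquad\kappa\equiv\theta-\sigma\theta^2 .
\end{equation}
The single vortex is suppressed when $\kappa>2/\pi$, that is, when
\begin{equation}\label{region}
\sigma<\frac\pi8\quad\text{for }T\le\frac\pi4,\qquad\qquad\sigma<T\Big(1-\frac{2T}\pi\Big)\quad\text{for }T\ge\frac\pi4 .
\end{equation}
The extremes of a single log-correlated landscape are by now understood in fine detail, down to the almost sure ergodic theorem for the frontier of branching Brownian motion \cite{ABK}. The subject of this paper is the passage from one vortex to the interacting gas. We show that the gas is in the Kosterlitz--Thouless phase in the whole region \eqref{region}, provided it is dilute.

\begin{teor}[Confinement]\label{main}
Assume \eqref{region}. There is $\eta_0>0$, and for every $\vare>0$ there is $M<\infty$, such that if $E_c\ge M\ln(2+1/T)$, then
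\begin{equation}\label{mainbound}
\E\exp\Big(\theta\big\{(1-\vare)\En(\xi)-F(\xi)\big\}\Big)\le2
\end{equation}
for all finite $\Lambda$, all $x,y\in\Z^2$ and all $|\eta|\le\eta_0$. The constants $\eta_0$ and $M$ depend on $T$ only through $\theta$. In particular, they are the same for all $T\le2\sigma$.
\end{teor}

By Jensen's inequality, $F(\xi)-\En(\xi)$ is at most the Gibbs average of $\ip{Q_\xi}{Q_q}$, which is an odd function of $A$. Together with \eqref{mainbound} this gives
\begin{equation}\label{twosided}
(1-\vare)\En(\xi)-\theta^{-1}\ln2\ \le\ \E F(\xi)\ \le\ \En(\xi).
\end{equation}
So the test charges attract each other logarithmically at all distances, and the dielectric constant tends to one as $E_c\to\infty$. The bound also holds for typical samples, since \eqref{mainbound} and \eqref{dipole} imply
\[
\PP\big[F(\xi)\le(1-2\vare)\En(\xi)\big]\le C|x-y|^{-2\pi\vare\theta\eta^2}.
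\]
The same proof covers the Villain model itself at weak disorder.

\begin{teor}[No core energy]\label{villain}
For every $\vare>0$ there are $c>0$ and $T_0\in(0,1)$ such that \eqref{mainbound} holds for all $E_c\ge0$, all finite $\Lambda$, all $x,y$ and all $|\eta|\le1/16$, whenever $T\le T_0$ and $\sigma\le c/\ln(1/T)$.
\end{teor}

The problem goes back to Rubinstein, Shraiman and Nelson \cite{RSN}. They obtained the condition $\sigma<T(1-2T/\pi)$ at all temperatures, and hence predicted that cooling destroys the ordered phase again before $T$ reaches $\sigma$. Korshunov \cite{Kor} and Mudry and Wen \cite{MW} questioned whether the phase exists at all for $\sigma>0$. The region \eqref{region}, which has no such reentrance, was proposed for $E_c\to\infty$ by Nattermann, Scheidl, Korshunov and Li \cite{NSKL}; see also Cha and Fertig \cite{CF}. Carpentier and Le Doussal \cite{CLD1} derived it from a renormalization group whose flow is the KPP equation. They stress that the argument for one vortex does not settle the question, because the other vortices screen both the interaction and the disorder. Theorem \ref{main} confirms the existence of the phase in the predicted region. Theorem \ref{villain} shows that without core energy it persists down to $T=e^{-c/\sigma}$, far below the reentrance temperature of \cite{RSN}.

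For $\sigma=0$, confinement was proved by Fr\"ohlich and Spencer \cite{FS} at low temperature, and by Marchetti and Klein \cite{MK} for all $T<\pi/2$ in the dilute gas. Theorem \ref{main} gives a new proof of this for small test charges. Falco \cite{Falco} constructed the transition line. These works use the sine-Gordon representation, in which the potential $A$ would produce complex weights. Disorder that keeps the model ferromagnetic can be handled by correlation inequalities, see \cite{DEG}. For random phase shifts, the rigorous tools known to us rest on the gauge identities of the Nishimori line, which is $T=\sigma$ for the Villain model \cite{ON}. On such a line Garban and Spencer \cite{GSp} proved long-range order in dimension at least three, and a related two-dimensional reconstruction problem was solved by Garban and Sep\'ulveda \cite{GSe}. We know of no earlier proof of confinement on an open set of parameters with $\sigma>0$.

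Three things are not proved here. We do not show that the gas screens outside \eqref{region}. We do not reach $T=0$, since our core energy has to grow like $\ln(1/T)$. Finally, our order parameter is the interaction of test charges, and we give no lower bound on the spin correlations of the XY model.

\section{Outline of the proof}\label{sec:outline}

The proof is a Peierls argument around the two test charges. We split a configuration into harmless neutral clusters and a {\it residue}. We then sum over the residue and show that the clusters hardly change its weight.

Distances are Euclidean, and the distance or diameter of charge distributions refers to their supports. A {\it configuration} is a finitely supported function $q:\Z^2\to\Z$, and $\|q\|\equiv\sum_x|q(x)|$. The letter $C$ denotes constants that may change from line to line. They are absolute unless stated otherwise.

A {\it scheme} consists of three nondecreasing sequences $(d_k,r_k,n_k)_{k\ge0}$ with $d_k<r_k$. A {\it cluster of level $k$} is a nonzero neutral configuration $\rho$ with $\diam\rho\le d_k$ and $\|\rho\|\le n_k$. Let $X\subset\Z^2$ be finite. A finite family of clusters $\rho_i$ with assigned levels $k_i$ is {\it $X$-separated} if
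\begin{equation}\label{sep}
\dist(\rho_i,\rho_{i'})>r_{\min\{k_i,k_{i'}\}}\quad(i\ne i'),\qquad\dist(\rho_i,X)>r_{k_i}.
\end{equation}
Let $\Omega(X)$ be the set of sums of $X$-separated families. It contains $0$ and is invariant under $q\mapsto-q$.

A restriction of $q$ to a subset of its support is {\it $k$-removable} if it is a cluster of level $k$ at distance more than $r_k$ from $X$ and from the rest of $q$. Since $d_k<r_k$, distinct $k$-removable parts are disjoint. We call $q$ {\it $X$-irreducible} if it has no $k$-removable part for any $k$. Starting from $q$, perform the steps $k=0,1,2,\dots$, where step $k$ deletes all $k$-removable parts of the current configuration. The deleted parts are the {\it canonical clusters} of $q$, and what remains is its {\it residue}. Multiscale decompositions into neutral clusters come from \cite{FS,MK}. The greedy form used here is that of G\'acs \cite{Gacs} and of Bravyi and Haah \cite{BH}.

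\begin{lem}\label{decoder}
For every scheme and every finite $X$ the following hold.
\begin{enumerate}
\item[(a)] The residue $\rho$ of $q$ is $X$-irreducible, and $q-\rho\in\Omega(X\cup\supp\rho)$.
\item[(b)] The residue of $q$ vanishes if and only if $q\in\Omega(X)$.
\item[(c)] If $q\in\Omega(X)$ has canonical clusters $\rho_i$ and $\omega_i\in\{\pm1\}$, then $\sum_i\omega_i\rho_i$ belongs to $\Omega(X)$ and has canonical clusters $\omega_i\rho_i$.
\end{enumerate}
\end{lem}

\begin{proof}
A cluster deleted at step $k$ is at distance more than $r_k$ from $X$, from $\rho$, and from all other clusters deleted at steps $\ge k$. This gives \eqref{sep} for the set $X\cup\supp\rho$. It also shows that at step $k$ the residue is at distance more than $r_k$ from everything else that is present. So a $k$-removable part of $\rho$ would have been deleted at that step. This proves (a) and one half of (b).

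Let $q$ be the sum of an $X$-separated family $(\rho_i)$. We claim that before step $k$ the configuration is a sum of neutral restrictions of those $\rho_i$ with $k_i\ge k$. These restrictions are more than $r_k>d_k$ apart. So each part deleted at step $k$ lies inside one of them, and what remains of that one is neutral. Moreover, each restriction with $k_i=k$ is zero or $k$-removable. The claim follows by induction, and with it (b).

For (c), suppose that the two configurations before step $k$ are $\sum_{k_i\ge k}\rho_i$ and $\sum_{k_i\ge k}\omega_i\rho_i$. They have the same support, and a set of diameter at most $d_k$ meets only one of these $\rho_i$. Hence the same sets are deleted from both at step $k$.
\end{proof}

We use the scales
\begin{equation}\label{scales}
\ell_j\equiv L^{(1+\gamma)^j},\qquad j\ge0,
\end{equation}
where $0<\gamma\le1/10$ is small and $L$ is large depending on $\gamma$. Unless another scheme is named, the words cluster, residue and irreducible, and the symbol $\Omega(X)$, refer to the scheme
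\begin{equation}\label{scheme1}
(d_k,r_k,n_k)=\big(\ell_{2k},\ \ell_{2k+2},\ (\ln\ell_{2k})^2\big).
\end{equation}
Let $Z_X(A)$ be the partition function \eqref{model} restricted to $q\in\Omega(X)$. Theorems \ref{main} and \ref{villain} follow from two statements. The first controls the sum over residues.

\begin{teor}[Energy versus entropy]\label{entropy}
For every $\kappa_1>2/\pi$ there are $\gamma\in(0,1/10]$ and $C_0,L_0<\infty$ such that, for $L\ge L_0$, $\mu\ge C_0\ln L$ and any set $X$ of two points,
\[
\sum_\rho e^{-\kappa_1\En(\rho)-\mu\|\rho\|}\le2,
\]
where the sum runs over all neutral $X$-irreducible configurations.
\end{teor}

The second says that the clusters respond only weakly to a field whose sources lie in $X$.

\begin{teor}[Dielectric estimate]\label{dielectric}
For every $\gamma\in(0,1/10]$ there are $\tau>0$ and $L_0<\infty$ with the following property. Let $L\ge L_0$, $1/T\le L^\tau$ and $\delta\equiv2L^{-\tau}$. Then for all $\sigma,E_c\ge0$, all finite $\Lambda$ and $X$, all flows $h$ with $\dv h$ supported in $X$, and all $\lambda>0$,
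\[
\E\Big[\Big(\frac{Z_X(A+h)}{Z(A)}\Big)^{\lambda T}\Big]\le\exp\Big(\frac12\big(\lambda\delta+\sigma\lambda^2\delta^2\big)|h|^2\Big).
\]
\end{teor}

Theorem \ref{entropy} is proved in Section \ref{sec:entropy}. The real difficulty lies in Theorem \ref{dielectric}. The disorder freezes a positive density of dipoles, and they generate a random potential of their own. Its tails must be controlled as accurately as those of the free field. The interaction of dipoles is not absolutely summable, so it cannot be bounded term by term. Nor do we have any control of the Gibbs measure restricted to $\Omega(X)$, which is a hard-core gas in an arbitrary external field.

We avoid the restricted measure by taking two replicas $q,q'\in\Omega(X)$. Their difference again splits into separated clusters, for a weaker scheme and for purely geometric reasons. Reversing one of these clusters exchanges $q$ and $q'$ on its support. This may lead out of $\Omega(X)$, but it does no harm, because the denominator $Z(A)$ is unrestricted. What remains is an Ising model for the signs of finitely many clusters at fixed positions. Its response is bounded in Section \ref{sec:response}, uniformly in the external field. The result is a deterministic inequality between four partition functions at two different values of the disorder. This inequality is exactly the hypothesis of the Pr\'ekopa--Leindler theorem.

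To combine the two theorems we need one more fact, in which the integrality of the charges enters.

\begin{lem}\label{integer}
For every neutral configuration $\rho$ and $\xi=\eta(\1_x-\1_y)$, one has $|\ip{Q_\xi}{Q_\rho}|\le2|\eta|\En(\rho)$.
\end{lem}

\begin{proof}
Take $\eta=1$ and $x\ne y$. Then $Q_\xi(u,v)=2\pi(\varphi(u)-\varphi(v))$, where $\varphi$ is the potential of the unit current from $x$ to $y$. It tends to zero at infinity and has its maximum at $x$ and its minimum at $y$. For $t\in(\varphi(y),\varphi(x))$ with $t\neq0$, the edges leaving $\{\varphi>t\}$ form a finite cut $\mathcal K_t$, and $\sum_{e\in\mathcal K_t}|\nabla\varphi(e)|=1$. Let $m_t\in\Z$ be the total charge of $\rho$ in $\{\varphi>t\}$. The flux of $Q_\rho$ through $\mathcal K_t$ is $2\pi m_t$, so by the Cauchy--Schwarz inequality
\[
4\pi^2|m_t|\le4\pi^2m_t^2\le\sum_{e\in\mathcal K_t}\frac{Q_\rho(e)^2}{|\nabla\varphi(e)|}.
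\]
Each edge belongs to $\mathcal K_t$ for a set of $t$ of measure $|\nabla\varphi(e)|$. Since $\ip{Q_\xi}{Q_\rho}=4\pi^2\sum_u\varphi(u)\rho(u)=4\pi^2\int m_t\,dt$, integration over $t$ gives the bound $|Q_\rho|^2=2\En(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{villain}]
We may assume $x\ne y$. Let $X=\{x,y\}$ and $X_\rho\equiv X\cup\supp\rho$. If $q'$ and $\rho$ have disjoint supports, then $H_A(\rho+q')=H_A(\rho)+H_{A-Q_\rho}(q')$. By Lemma \ref{decoder}(a),
\[
Z(A-Q_\xi)\le\sum_\rho e^{-H_{A-Q_\xi}(\rho)/T}\,Z_{X_\rho}(A-Q_\xi-Q_\rho),
\]
where $\rho\in\mathcal Q_\Lambda$ is $X$-irreducible. By Lemma \ref{integer},
\[
H_{A-Q_\xi}(\rho)\ge(1-2|\eta|)\En(\rho)-\ip{A}{Q_\rho}+E_c\|\rho\|.
\]
We divide by $Z(A)$ and raise to the power $\theta T\le1$, which is subadditive. In each term we apply H\"older's inequality with conjugate exponents $p,p'$. The first factor is
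\[
\big(\E e^{p\theta\ip{A}{Q_\rho}}\big)^{1/p}=e^{p\sigma\theta^2\En(\rho)}.
\]
For the second we use Theorem \ref{dielectric} with the set $X_\rho$, with $h=-Q_\xi-Q_\rho$ and with $\lambda=p'\theta$. Since $\sigma\theta\le1/2$, this factor is at most $e^{\theta\delta|h|^2}$ as soon as $p'\delta\le2$. Also $|h|^2\le4\En(\xi)+4\En(\rho)$. Recalling \eqref{defF}, we obtain
\begin{equation}\label{master}
\E e^{\theta\{(1-4\delta)\En(\xi)-F(\xi)\}}\le\sum_\rho\exp\Big(-\theta\big(1-2|\eta|-p\sigma\theta-4\delta\big)\En(\rho)-\theta E_c\|\rho\|\Big).
\end{equation}

For Theorem \ref{main}, we have $\theta(1-\sigma\theta)=\kappa>2/\pi$. So we can choose $p>1$, $\eta_0>0$ and $\delta_0\in(0,2/p']$ such that
\[
\kappa_1\equiv\theta(1-2\eta_0-p\sigma\theta-4\delta_0)>2/\pi .
\]
Take $\gamma$ from Theorem \ref{entropy}. Then take the least $L$ that is allowed in Theorems \ref{entropy} and \ref{dielectric} and for which $\delta\le\min\{\delta_0,\vare/4\}$. It satisfies $\ln L\le M_1\ln(2+1/T)$, where $M_1$ depends only on $\sigma,\theta,\vare$. If $\theta E_c\ge C_0\ln L$, the right side of \eqref{master} is at most $2$. This proves Theorem \ref{main}.

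For Theorem \ref{villain}, take $p=5/4$, $\eta_0=1/16$ and $\delta_0=1/32$. The coefficient of $-\En(\rho)$ in \eqref{master} is then at least $\theta/8$. From $(2\pi\rho(u))^2\le4\sum_{v\sim u}Q_\rho(u,v)^2$ we get $\En(\rho)\ge2\|\rho\|$. Hence, for $\theta\ge8$,
\[
\tfrac18\theta\En(\rho)\ge\En(\rho)+(\tfrac14\theta-2)\|\rho\| .
\]
We apply Theorem \ref{entropy} with $\kappa_1=1$ and $\mu=\theta/4-2$, and choose $L$ as before. Now $M_1$ depends only on $\vare$. The condition $\mu\ge C_0M_1\ln(2+1/T)$ holds if $T\le T_0$ and $\sigma\le c/\ln(1/T)$, with $T_0$ and $c$ small enough.
\end{proof}

Below we use a few standard facts about $\Z^2$: the Poincar\'e inequality on square annuli, the mean value inequality for discrete harmonic functions, the bound $C\ln N$ on effective resistances in a square of side $N$, and the density of finitely supported divergence-free flows among all divergence-free flows.

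\section{Energy versus entropy}\label{sec:entropy}

Let $\rho\ne0$ be neutral and $X$-irreducible, and put $n\equiv\|\rho\|$ and $Y\equiv X\cup\supp\rho$. Let $\mathcal T$ be a minimal spanning tree of $Y$ in which the two points of $X$ are identified. Equivalently, $\mathcal T$ is a forest rooted at $X$. It has at most $n$ edges, with lengths $t_e\ge1$. We measure the entropy of $\rho$ by
\[
\Ss(\rho)\equiv\sum_{e\in\mathcal T}\ln t_e .
\]

\begin{lem}\label{energy}
For $L$ large, $\En(\rho)\ge\pi(1-10\gamma)\Ss(\rho)-Cn\ln L$.
\end{lem}

\begin{proof}
For $s\ge1$, join the points of $Y$ that are at distance at most $s$. Call a connected component {\it free} if it does not meet $X$. By Kruskal's algorithm, the number of free components is $\#\{e:t_e>s\}$, and each of them is connected by edges of $\mathcal T$ of length at most $s$. Therefore
\begin{equation}\label{Sint}
\Ss(\rho)=\int_1^\infty\#\{\text{free components at scale }s\}\,\frac{ds}s .
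\end{equation}
Let $U$ range over the sets that are free components at some scale. Any two of them are nested or disjoint, so there are at most $2n$. Put
\[
D_U\equiv\max\{1,\diam U\},\qquad t_U\equiv\dist(U,Y\setminus U),\qquad n_U\equiv\sum_{u\in U}|\rho(u)| .
\]
The set $U$ can be a component only for $s<t_U$. Some edge of $\mathcal T$ of length $t_U$ leaves $U$, and $U$ is the component of its endpoint at scales just below $t_U$. So each edge serves at most two sets, and
\begin{equation}\label{twice}
\sum_U\ln t_U\le2\Ss(\rho).
\end{equation}
We split the pairs $(U,s)$ that contribute to \eqref{Sint} into three classes.

{\it Class 1: $s<D_U$.} The edges of $\mathcal T$ in $U$ of length at most $s$ then have total length at least $s$. So there are at most $s^{-1}\sum_{e:t_e\le s}t_e$ such components at scale $s$. Their contribution is at most $\sum_et_e\int_{t_e}^\infty s^{-2}ds\le n$.

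{\it Class 2: $s\ge D_U$ and the total charge of $U$ is not zero.} The contribution of $U$ is at most $\ln_+(t_U/D_U)$. Put $r=3D_U$ and $R=t_U/10$, and suppose $r<R$. Fix $x_U\in U$ and let
\[
\varphi(z)\equiv\ln_+\big(R/\max\{r,|z-x_U|\}\big).
\]
This function equals $\ln(R/r)$ on $U$ and vanishes on $Y\setminus U$. Comparison with an integral gives $\sum_e|\nabla\varphi(e)|^2\le2\pi\ln(R/r)+C$. Summation by parts gives
\[
|\ip{Q_\rho}{\nabla\varphi}|=2\pi\Big|\sum_z\rho(z)\varphi(z)\Big|\ge2\pi\ln(R/r).
\]
By the Cauchy--Schwarz inequality, the edges with $\nabla\varphi\ne0$ contribute at least $\pi\ln(R/r)-C$ to $\En(\rho)$.

These edges lie in the annulus $2D_U<|z-x_U|<t_U/5$, and the annuli of different sets are disjoint. Indeed, if $U\cap U'=\emptyset$, then $|x_U-x_{U'}|\ge\max\{t_U,t_{U'}\}$. If $U\subsetneq U'$, then $t_U\le D_{U'}$, so the annulus of $U$ lies within distance $2D_{U'}$ of $x_{U'}$. Hence Class 2 contributes at most $\En(\rho)/\pi+Cn$.

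{\it Class 3: $s\ge D_U$ and $U$ is neutral.} Let $m\equiv\max\{L,D_U,e^{\sqrt{n_U}}\}$, and let $k$ be least with $\ell_{2k}\ge m$. Then $\ell_{2k}\le m^{(1+\gamma)^2}$, and the restriction of $\rho$ to $U$ is a cluster of level $k$. It is not removable, so
\[
s<t_U\le\ell_{2k+2}\le m^{(1+\gamma)^4}\le m^{1+5\gamma}.
\]
Thus one of the following occurs.
\begin{itemize}
\item $s<L^2$. These pairs contribute at most $2n\ln L$.
\item $s\ge L^2$ and $n_U>(\ln s)^2/4$. There are at most $4n/(\ln s)^2$ such components at scale $s$. They contribute at most $2n/\ln L$.
\item $D_U\le s<D_U^{1+5\gamma}$. Here $D_U<t_U$, so by \eqref{twice} these pairs contribute at most $5\gamma\sum_U\ln t_U\le10\gamma\Ss(\rho)$.
\end{itemize}
Adding the three classes gives $\Ss(\rho)\le\En(\rho)/\pi+10\gamma\Ss(\rho)+Cn\ln L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
Choose $\gamma$ so that $\nu\equiv\pi\kappa_1(1-10\gamma)>2$. In this proof the constants depend on $\kappa_1$. By Lemma \ref{energy}, a term with $\|\rho\|=n\ge1$ is at most
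\[
(L^Ce^{-\mu})^n\prod_{e\in\mathcal T}t_e^{-\nu}.
\]
The configuration $\rho$ is determined by the shape of $\mathcal T$, by the displacement vectors along its edges, and by the charges at its vertices. The shape is a pair of rooted plane trees with at most $n$ edges in total, so there are at most $C^n$ shapes. There are at most $C^n$ ways to put integers of total absolute value $n$ on at most $n+2$ vertices. Each displacement contributes $\sum_{z\in\Z^2\setminus\{0\}}|z|^{-\nu}<\infty$. The terms with $\rho\ne0$ therefore sum to at most $\sum_{n\ge1}(CL^Ce^{-\mu})^n$. This is at most $1$ if $\mu\ge C_0\ln L$ with $C_0$ large. The term $\rho=0$ equals $1$.
\end{proof}

\section{The dielectric estimate}\label{sec:dielectric}

We first show in Subsection \ref{sub:super} that the difference of two replicas is a sum of separated clusters. In Subsection \ref{sub:swap} we exchange these clusters and deduce Theorem \ref{dielectric} from a bound for an Ising model.

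\subsection{Superposition of two replicas}\label{sub:super}

Let $\alpha\in(0,1]$ be the absolute constant of Lemma \ref{decay} below, and put $\tau\equiv\alpha\gamma/10$. We introduce a second scheme,
\begin{equation}\label{scheme2}
(d_j^*,r_j^*,n_j^*)=\big(2\ell_j,\ \tfrac12\ell_{j+1},\ \ell_j^{\tau}\big),
\end{equation}
and write $\Omega^*(X)$ for the corresponding set of sums of $X$-separated families.

\begin{lem}\label{super}
Let $L$ be large depending on $\gamma$. If $q,q'\in\Omega(X)$, then $q-q'\in\Omega^*(X)$.
\end{lem}

\begin{proof}
Write $q$ and $q'$ as sums of two $X$-separated families for the scheme \eqref{scheme1}. Draw an arrow from a cluster of level $k$ to each cluster of the other family that has level at least $k$ and is within distance $\ell_{2k+1}$ of it. At most one arrow leaves a cluster, since two targets would be within distance $2\ell_{2k+1}+\ell_{2k}<\ell_{2k+2}$ of each other. An arrow between clusters of equal level is reciprocated, and every other arrow increases the level.

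Following the arrows from any cluster, we thus arrive at a {\it head} of one of two kinds. It is either a single cluster from which no arrow leaves, or a pair of clusters of equal level that point to each other. A {\it group} consists of all clusters that lead to a given head. If the head has level $k$, we give the group the {\it order} $j=2k$ in the first case and $j=2k+1$ in the second.

Following arrows through increasing levels $i<k$ moves a point by at most $\sum_{i<k}(\ell_{2i}+\ell_{2i+1})\le\ell_{2k}/10$. Hence:
\begin{equation}\label{near}
\begin{gathered}
\text{every point of a group of order at least $2k$ lies within}\\
\text{distance $\ell_{2k}/10$ of a member of that group of level at least $k$.}
\end{gathered}
\end{equation}
Let $\G$ be a group of order $j\in\{2k,2k+1\}$. By \eqref{near}, $\diam\G\le2\ell_j$ and $\dist(\G,X)>\ell_{j+1}/2$.

Let $\G'$ be another group of order at least $j$, and let $\rho'$ be a member of $\G'$ of level at least $k$. If $j=2k$, then $\rho'$ is at distance more than $\ell_{2k+1}$ from the head of $\G$, whichever family it belongs to. If $j=2k+1$, then $\rho'$ is in the same family as one of the two clusters in the head of $\G$, and is at distance more than $\ell_{2k+2}$ from that one. In both cases \eqref{near} and the bound on $\diam\G$ give $\dist(\G,\G')>\ell_{j+1}/2$.

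Finally, let $m_i$ be the sum of $\|\rho\|$ over the members of $\G$ of level at least $i$. Then $m_k\le2n_k$. A member of level $i<k$ is within distance $\ell_{2i+1}$ of a point of a member of higher level in the other family. A given point of a given member serves at most one cluster of level $i$. Therefore $m_i\le(1+n_i)m_{i+1}$, and
\[
m_0\le2\big(1+(\ln\ell_j)^2\big)^{j+1}\le\ell_j^\tau .
\]
The last inequality holds for all $j$ if $L$ is large, because $\ln\ell_j=(1+\gamma)^j\ln L$.

The part of $q-q'$ coming from a group of order $j$ is thus either zero or a cluster of level $j$ for the scheme \eqref{scheme2}, and these clusters are $X$-separated.
\end{proof}

\subsection{Exchanging clusters}\label{sub:swap}

Let $(\rho_i)$ be an $X$-separated family for the scheme \eqref{scheme2}. For signs $\omega_i\in\{\pm1\}$ write $D_\omega\equiv\sum_i\omega_i\rho_i$. For $b>0$ and a flow $w$, define
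\begin{equation}\label{Phi}
\Phi(w)\equiv\frac1b\ln\sum_\omega\exp\Big(-b\big\{\En(D_\omega)-\ip{w}{Q_{D_\omega}}\big\}\Big).
\end{equation}
The proof of Theorem \ref{dielectric} rests on the following bound, which is proved in Section \ref{sec:response}.

\begin{teor}\label{response}
Let $L$ be large depending on $\gamma$, let $b\le L^\tau$, and put $\delta=2L^{-\tau}$. For every flow $w$, and every flow $h$ with $\dv h$ supported in $X$,
\[
|\nabla\Phi(w+h)-\nabla\Phi(w)|\le\delta|h| .
\]
\end{teor}

In other words, $|\nabla^2\Phi(w)h|\le\delta|h|$ for all $w$. The function $\Phi$ is even, so $\nabla\Phi(0)=0$. As the Hessian is symmetric,
\[
\ip{\nabla\Phi(w)}{h}=\int_0^1\ip{w}{\nabla^2\Phi(tw)h}\,dt\le\delta|h||w| .
\]
Integrating once more, we get
\begin{equation}\label{increment}
\Phi(w+2h)-\Phi(w)\le2\delta|h|\big(|w|+|h|\big).
\end{equation}

\begin{prop}\label{four}
Under the assumptions of Theorem \ref{dielectric}, for any two deterministic flows $A$ and $A'$,
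\[
Z_X(A+h)\,Z_X(A'-h)\le\exp\Big(\frac\delta T|h|\big(|A-A'|+|h|\big)\Big)\,Z(A)\,Z(A').
\]
\end{prop}

\begin{proof}
We pass to the sum $S=q+q'$ and the difference $D=q-q'$, as in Ginibre's method \cite{Gin}. The exchange that follows is in the spirit of cluster swapping \cite{Shef}. We have
\begin{equation}\label{SD}
\begin{aligned}
H_{A+h}(q)+H_{A'-h}(q')={}&\frac12\Big\{\En(S)-\ip{A+A'}{Q_S}+E_c\sum_x\big(S(x)^2+D(x)^2\big)\Big\}\\
&+\frac12\Big\{\En(D)-\ip{A-A'+2h}{Q_D}\Big\}.
\end{aligned}
\end{equation}
Let $\mathcal P$ be the set of pairs $(q,q')\in\mathcal Q_\Lambda^2$ with $D\in\Omega^*(X)$. By Lemma \ref{super},
\[
Z_X(A+h)Z_X(A'-h)\le\sum_{(q,q')\in\mathcal P}e^{-(H_{A+h}(q)+H_{A'-h}(q'))/T}.
\]
Keep $S$ fixed and reverse the signs of some canonical clusters of $D$, taken for the scheme \eqref{scheme2}. This preserves the support, the parity and the neutrality of $D$, so it produces another pair in $\mathcal Q_\Lambda^2$. By Lemma \ref{decoder}(b) and (c), these moves partition $\mathcal P$ into classes, each indexed by the signs $\omega$ of a fixed separated family.

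The first line of \eqref{SD} is constant on a class and does not involve $h$. The sum over a class is therefore a factor independent of $h$ times $e^{b\Phi(A-A'+2h)}$, with $b=1/(2T)$. By \eqref{increment} it is at most $\exp(\delta|h|(|A-A'|+|h|)/T)$ times its value at $h=0$. The values at $h=0$ sum to at most $Z(A)Z(A')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dielectric}]
The partition functions depend on $A$ only through the variables $\ip{A}{Q_q}$, $q\in\mathcal Q_\Lambda$. So we may take $A$ to be a centered Gaussian vector with covariance $\sigma\,\mathrm{Id}$ in the finite-dimensional space spanned by these $Q_q$. Put
\[
f(A)\equiv T\ln\frac{Z_X(A+h)}{Z(A)}.
\]
Both $Z$ and $Z_X$ are even functions. So Proposition \ref{four} says that
\[
f(A)+f(-A')\le\delta|h|\big(|A-A'|+|h|\big).
\]
If $\sigma=0$, the choice $A=A'=0$ proves the claim. If $\sigma>0$, then
\begin{equation}\label{tau}
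\lambda f(A)+\lambda f(-A')\le\frac{|A-A'|^2}{4\sigma}+c_0,\qquad c_0\equiv(\lambda\delta+\sigma\lambda^2\delta^2)|h|^2 .
\end{equation}
We conclude as in Maurey's proof of Gaussian concentration \cite{Mau}. The Pr\'ekopa--Leindler inequality states that $\int u_0\int u_1\le(\int u)^2$ for nonnegative functions with $u_0(A)u_1(A')\le u(\frac{A+A'}2)^2$. Let $g$ be the density of $A$. Then
\[
g(A)\,g(A')\,e^{|A-A'|^2/(4\sigma)}=g\big(\tfrac{A+A'}2\big)^2 .
\]
By \eqref{tau}, the hypothesis holds for $u_0(A)=e^{\lambda f(A)}g(A)$, $u_1(A')=e^{\lambda f(-A')}g(A')$ and $u=e^{c_0/2}g$. Hence $(\E e^{\lambda f})^2\le e^{c_0}$.
\end{proof}

Gaussian concentration also drives the Peierls argument of Ding and Zhuang for the random field Ising model \cite{DZ}. There the required Lipschitz bound is immediate. Here it is replaced by Proposition \ref{four}.

\section{Uniform bounds for the response}\label{sec:response}

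It remains to prove Theorem \ref{response}. In this section all clusters and levels refer to the scheme \eqref{scheme2}, and $\Box_s(x)$ denotes the lattice square with center $x$ and half-side $s$.

The Ising model \eqref{Phi} is not at high temperature, because a large cluster strongly polarizes the small ones around it. We therefore sum over the signs one level at a time. Each sum is accompanied by an integration over the divergence-free part of the electric field near the cluster, and this keeps the effective action uniformly convex. Restoring convexity by a partial integration is an idea of Cotar, Deuschel and M\"uller \cite{CDM}.

For a square $B$, let $\Cc(B)$ be the space of divergence-free flows supported on the edges of $B$. Let $\Cc$ be any finite-dimensional space of divergence-free flows, $\Pi$ the orthogonal projection onto it, and $\Pi^\perp=1-\Pi$. For a function $W$ of finitely many edge variables, set
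\begin{equation}\label{defR}
(\RR_\Cc W)(J)\equiv\frac1b\ln\int_\Cc\exp\Big(-\frac b2|\psi|^2+bW(\Pi^\perp J+\psi)\Big)d\psi .
\end{equation}
All functions $W$ below are $C^2$ with bounded first and second derivatives. This class is preserved by \eqref{defR} and by the operation $\frac1b\ln\sum e^{bW}$ on finite families.

We write $|J|_E$ for the norm of a flow restricted to a set of edges $E$. For a random flow we write $\|J\|_E\equiv(\E|J|_E^2)^{1/2}$, and we omit $E$ when it is the set of all edges. In this section $\E$ refers to auxiliary randomness, not to the disorder.

\subsection{A coupling}

The next lemma shows that \eqref{defR} does not increase the Lipschitz constant of the gradient. It uses two Langevin dynamics driven by the same noise, as in Funaki and Spohn \cite{FuS}.

\begin{lem}\label{coupling}
Let $\mathcal A$ be a linear space of flows that contains the divergence-free flows. Assume that, for some $\delta\le1/2$,
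\begin{equation}\label{lip}
|\nabla W(J+h)-\nabla W(J)|\le\delta|h|\qquad\text{for all $J$ and all }h\in\mathcal A .
\end{equation}
Then for every $J$ and every $h\in\mathcal A$ there are random flows $Y,K,N$ such that
\begin{gather}
K=\Pi^\perp h+\Pi N,\qquad\nabla\RR_\Cc W(J+h)-\nabla\RR_\Cc W(J)=\Pi^\perp\E N,\label{KN}\\
\|N\|_E\le\|\nabla W(Y+K)-\nabla W(Y)\|_E\quad\text{for every set of edges }E.\label{Nloc}
\end{gather}
Moreover $\|K\|\le2|h|$ and $\|N\|\le|h|$, and $\RR_\Cc W$ satisfies \eqref{lip} with the same $\delta$.
\end{lem}

\begin{proof}
We have $\nabla\RR_\Cc W(J)=\Pi^\perp\E\nabla W(\Pi^\perp J+\psi)$, where the law of $\psi$ is the normalized integrand of \eqref{defR}. This law is invariant for the diffusion on $\Cc$ given by
\[
d\psi_t=\big(-\psi_t+\Pi\nabla W(\Pi^\perp J+\psi_t)\big)dt+\sqrt{2/b}\;d\beta_t,
\]
where $\beta$ is a standard Brownian motion in $\Cc$. By \eqref{lip}, two solutions with the same noise approach each other at rate at least $1-\delta$. Starting the equation at time $-\infty$ thus gives a stationary solution that is a function of the noise. Let $\psi_t$ and $\psi_t'$ be these solutions for $J$ and for $J+h$, with the same noise. They are jointly stationary. Put
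\[
\begin{gathered}
Y_t=\Pi^\perp J+\psi_t,\qquad K_t=\Pi^\perp h+\psi_t'-\psi_t,\\
G_t=\nabla W(Y_t+K_t)-\nabla W(Y_t).
\end{gathered}
\]
Then $\frac d{dt}(\psi_t'-\psi_t)=-(\psi'_t-\psi_t)+\Pi G_t$, and $G_t$ is bounded. Hence $\psi_0'-\psi_0=\Pi N$, where $N\equiv\int_{-\infty}^0e^tG_t\,dt$. Take $Y=Y_0$ and $K=K_0$. Stationarity gives $\E N=\E G_0$, and so \eqref{KN}. Together with Jensen's inequality it gives \eqref{Nloc}.

Since $K\in\mathcal A$, we have $\|N\|\le\delta\|K\|$, that is,
\[
\|\Pi^\perp N\|^2+\|\Pi N\|^2\le\delta^2\big(|\Pi^\perp h|^2+\|\Pi N\|^2\big).
\]
It follows that $\|\Pi^\perp N\|\le\delta|h|$, which is \eqref{lip} for $\RR_\Cc W$. Finally, $\|K\|\le|h|+\delta\|K\|$ gives the bounds on $K$ and $N$.
\end{proof}

\subsection{Proof of Theorem \ref{response}}

For a cluster $\rho_i$ of level $j$, fix $x_i\in\supp\rho_i$ and put
\[
B_i\equiv\Box_{\ell_{j+1}/10}(x_i),\qquad B_i^+\equiv\Box_{\ell_{j+1}/8}(x_i).
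\]
By \eqref{sep}, the squares $B_i^+$ of a given level are disjoint. They avoid $X$ and all clusters of higher level. Let $P_i$ be the flow of least norm that is supported in $B_i$ and has divergence $\rho_i$. Then $P_i\perp\Cc(B_i)$. The bound on effective resistances gives
\begin{equation}\label{Pbound}
|P_i|^2\le C\|\rho_i\|^2\ln\ell_{j+1}\le C\ell_j^{2\tau}\ln\ell_j .
\end{equation}
Let $\mathcal A_j$ be the space of flows whose divergence vanishes on $B_i$ for every cluster of level less than $j$. It contains $P_i$ if $\rho_i$ has level $j$. It also contains every flow whose divergence is supported in $X$.

We define functions $W_j$ recursively, starting from $W_0=0$. Let $I_j$ index the clusters of level $j$, and let $\Cc_j\equiv\bigoplus_{i\in I_j}\Cc(B_i)$. For $\omega\in\{\pm1\}^{I_j}$ put $P_\omega\equiv\sum_{i\in I_j}\omega_iP_i$, and set
\begin{equation}\label{recursion}
W_j^\omega(J)\equiv-\ip{J}{P_\omega}+(\RR_{\Cc_j}W_j)(J+P_\omega),\qquad W_{j+1}\equiv\frac1b\ln\sum_\omega e^{bW_j^\omega}.
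\end{equation}

\begin{prop}\label{induction}
Let $L$ be large depending on $\gamma$, and let $b\le L^\tau$. For every $j\ge0$:
\begin{enumerate}
\item[(i)] $W_j$ is a finite sum of terms, each depending only on the edges in a set of diameter at most $\ell_j$;
\item[(ii)] $W_j$ satisfies \eqref{lip} with $\mathcal A=\mathcal A_j$ and with the constant $\delta_j\equiv\sum_{k<j}\ell_k^{-\tau}\le2L^{-\tau}$.
\end{enumerate}
\end{prop}

We first deduce Theorem \ref{response}. Let $\Gamma$ be a square that contains all the $B_i^+$, and put
\[
\mathcal I(W,w)\equiv\int_{\Cc(\Gamma)}\exp\Big(-\frac b2|w+\psi|^2+bW(w+\psi)\Big)d\psi .
\]
Let $\Pi$ be the projection onto $\Cc_j$. For $\psi\in\Cc_j$,
\[
|\Pi^\perp J+P_\omega+\psi|^2=|\Pi^\perp J|^2+2\ip{J}{P_\omega}+|P_\omega|^2+|\psi|^2 ,
\]
and $|P_\omega|$ does not depend on $\omega$. Also $W_{j+1}(J)$ depends only on $\Pi^\perp J$. Integrating first along $\Cc_j\subset\Cc(\Gamma)$, we therefore find
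\[
\sum_{\omega\in\{\pm1\}^{I_j}}\mathcal I(W_j,w+P_\omega)=c_j\,\mathcal I(W_{j+1},w),
\]
with $c_j$ independent of $w$. Let $m$ exceed all levels that occur. Iteration gives
\begin{equation}\label{iterate}
\sum_\omega\mathcal I\Big(0,w+\sum_i\omega_iP_i\Big)=c\,\mathcal I(W_m,w),
\end{equation}
where $\omega$ now runs over the signs of all clusters.

Let $\Pi_\Gamma$ be the projection onto $\Cc(\Gamma)$, and put $Q_\omega^\Gamma\equiv\Pi_\Gamma^\perp\sum_i\omega_iP_i$. Both sides of \eqref{iterate} contain the factor $\exp(-\frac b2|\Pi_\Gamma^\perp w|^2)$. Cancelling it and replacing $\omega$ by $-\omega$, we get
\[
\frac1b\ln\sum_\omega\exp\Big(-\frac b2|Q^\Gamma_\omega|^2+b\ip{w}{Q_\omega^\Gamma}\Big)=(\RR_{\Cc(\Gamma)}W_m)(w)+\text{const}.
\]
By Proposition \ref{induction} and Lemma \ref{coupling}, the right side satisfies \eqref{lip} on $\mathcal A_m$ with $\delta=2L^{-\tau}$. As $\Gamma\uparrow\Z^2$, each of the finitely many flows $Q_\omega^\Gamma$ converges in norm to $Q_{D_\omega}$. So the gradient of the left side converges to $\nabla\Phi(w)$. This proves Theorem \ref{response}.\hfill$\square$

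\subsection{Proof of Proposition \ref{induction}}

The bound $\sum_k\ell_k^{-\tau}\le2L^{-\tau}$ holds for $L$ large. Both claims are trivial for $j=0$. Assume them for $j$.

For $i\in I_j$, let $U_i$ be the sum of the terms of $W_j$ that involve an edge of $B_i$. By (i), $U_i$ depends only on the edges of $B_i^+$. These squares are disjoint, so the integral in \eqref{recursion} factorizes:
\begin{equation}\label{factor}
\begin{gathered}
W_j^\omega=\Big(W_j-\sum_{i\in I_j}U_i\Big)+\sum_{i\in I_j}U_i^{\omega_i},\\
U_i^\pm(J)\equiv\mp\ip{J}{P_i}+(\RR_{\Cc(B_i)}U_i)(J\pm P_i).
\end{gathered}
\end{equation}
Thus $W_{j+1}$ arises from $W_j$ by replacing each $U_i$ by $\frac1b\ln(e^{bU_i^+}+e^{bU_i^-})$. This function depends only on the edges of $B_i^+$, whose diameter is less than $\ell_{j+1}$. This proves (i) for $j+1$.

Fix $J$, and give $\omega$ the law proportional to $e^{bW_j^\omega(J)}$. By \eqref{factor}, the $\omega_i$ are independent. Put
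\[
v_i\equiv\tfrac12\big(\nabla U_i^+(J)-\nabla U_i^-(J)\big).
\]
This flow is supported in $B_i^+$, and $\nabla W_j^\omega(J)-\sum_i\omega_iv_i$ does not depend on $\omega$. Differentiating \eqref{recursion} twice, we obtain
\begin{equation}\label{hessian}
\nabla^2W_{j+1}(J)h=\E_\omega\big[\nabla^2W_j^\omega(J)h\big]+b\sum_{i\in I_j}\operatorname{Var}(\omega_i)\ip{v_i}{h}\,v_i .
\end{equation}
Let $h\in\mathcal A_{j+1}\subset\mathcal A_j$. By Lemma \ref{coupling}, the first term has norm at most $\delta_j|h|$. The second is controlled by the following lemma.

\begin{lem}\label{decay}
There are absolute constants $\alpha\in(0,1]$ and $\delta_*\in(0,1/2]$ with the following property. Let $L$ be large depending on $\gamma$, and suppose that $W_j$ satisfies {\rm(i)} and {\rm(ii)} with $\delta_j\le\delta_*$. Then for $i\in I_j$ and every flow $h$ that is divergence-free on $B_i$,
\[
|v_i|\le C|P_i|,\qquad|\ip{v_i}{h}|\le C\ell_j^{-\alpha\gamma/2}|P_i|\,|h|_{B_i^+}.
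\]
\end{lem}

We have $\delta_j\le\delta_*$ for $L$ large. The $v_i$ have disjoint supports, and $\alpha\gamma/2=5\tau$. By Lemma \ref{decay}, \eqref{Pbound} and $b\le\ell_j^\tau$, the second term of \eqref{hessian} has norm at most
\[
Cb\,\ell_j^{-5\tau}\ell_j^{2\tau}(\ln\ell_j)\,|h|\le C\ell_j^{-2\tau}(\ln\ell_j)\,|h|\le\ell_j^{-\tau}|h|
\]
for $L$ large. Hence $|\nabla^2W_{j+1}(J)h|\le\delta_{j+1}|h|$ for all $J$. This is (ii) for $j+1$.\hfill$\square$

\medskip

For Lemma \ref{decay} we must show that the polarization cloud of a cluster stays close to the cluster. We use Widman's hole-filling argument \cite{Wid}, which needs a way to cut off a flow without creating divergence. Write $\Box_s=\Box_s(x_i)$. Let $|K|_{>s}$ be the norm of $K$ on the edges not contained in $\Box_s$, and define $\|K\|_{>s}$ likewise.

\begin{lem}\label{cutoff}
Let $s\ge4$ be an integer, and let $K$ be a finitely supported flow with $\dv K$ supported in $\Box_s$. There is a divergence-free flow $K^{(s)}$, linear in $K$, that vanishes on the edges of $\Box_s$ and equals $K$ on the edges not contained in $\Box_{2s}$. On the set $E$ of all remaining edges it satisfies $|K^{(s)}|_E\le C|K|_E$.
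\end{lem}

\begin{proof}
The divergence of $K$ vanishes outside $\Box_s$, and the total flux out of $\Box_s$ is zero. So there is a stream function $\phi$ on the faces not contained in $\Box_s$, whose increment across each edge not contained in $\Box_s$ is the value of $K$ on that edge. Normalize $\phi$ to have mean zero on the ring of faces between $\Box_s$ and $\Box_{2s}$. By the Poincar\'e inequality, the sum of $\phi^2$ over this ring is at most $Cs^2|K|_E^2$. Let $\chi$ be a $C/s$-Lipschitz function on the faces, with values in $[0,1]$, which is $0$ inside $\Box_{s+1}$ and $1$ on the faces not contained in $\Box_{2s-1}$. The flow with stream function $\chi\phi$ has the required properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{decay}]
Let $\Pi$ be the projection onto $\Cc\equiv\Cc(B_i)$. The function $W_j-U_i$ does not involve the edges of $B_i$, so
\[
2v_i=-2P_i+\nabla\RR_\Cc W_j(J+P_i)-\nabla\RR_\Cc W_j(J-P_i).
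\]
We apply Lemma \ref{coupling} to $W_j$ at the point $J-P_i$, in the direction $2P_i\in\mathcal A_j$. It yields random flows with $K=2P_i+\Pi N$ and $\|K\|+\|N\|\le C|P_i|$. In particular, $K$ is supported in $B_i$ and has divergence $2\rho_i$. Moreover,
\begin{equation}\label{vKN}
N-K=\Pi^\perp N-2P_i\ \perp\ \Cc,\qquad2v_i=\E[N-K].
\end{equation}
This already gives $|v_i|\le C|P_i|$.

Let $s$ be an integer with $2\ell_j\le s\le\ell_{j+1}/60$, and put $e(s)\equiv\|K\|_{>s}^2$. By (i), the component of $\nabla W_j$ on an edge not contained in $\Box_{3s}$ depends only on edges not contained in $\Box_{2s}$. On those edges $K=K^{(s)}$. The flow $K^{(s)}$ is divergence-free, so \eqref{Nloc} and (ii) give
\begin{equation}\label{Nout}
\|N\|_{>3s}\le\big\|\nabla W_j(Y+K^{(s)})-\nabla W_j(Y)\big\|\le\delta_j\|K^{(s)}\|\le C\delta_j\,e(s)^{1/2}.
\end{equation}
Next, $\Box_{6s}\subset B_i$, so $K^{(3s)}\in\Cc$. By \eqref{vKN}, $\ip{K}{K^{(3s)}}=\ip{N}{K^{(3s)}}$. We take expectations. By Lemma \ref{cutoff}, the left side is at least $e(6s)-C(e(3s)-e(6s))$. By \eqref{Nout}, the right side is at most $C\delta_je(s)$. Since $e$ is nonincreasing, there is an absolute $C_1\ge1$ such that
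\[
e(6s)\le C_1\big(e(s)-e(6s)\big)+C_1\delta_j\,e(s).
\]
With $\delta_*\equiv1/(2C_1)$ this gives
\[
e(6s)\le\frac{C_1+1/2}{C_1+1}\,e(s).
\]
By iteration, there is an absolute $\alpha\in(0,1]$ such that $e(s)\le C(\ell_j/s)^{2\alpha}|P_i|^2$ for all $s$ in the above range. We take $s=\lceil(\ell_j\ell_{j+1})^{1/2}\rceil=\lceil\ell_j^{1+\gamma/2}\rceil$, which lies in this range for $L$ large. Then \eqref{vKN} and \eqref{Nout} give
\begin{equation}\label{vout}
|v_i|_{>3s}\le C\ell_j^{-\alpha\gamma/2}|P_i| .
\end{equation}

Finally, let $h$ be divergence-free on $B_i$, and put $\tilde h\equiv\Pi^\perp h$. By \eqref{vKN}, $\ip{v_i}{h}=\ip{v_i}{\tilde h}$. Also $|\tilde h|_{B_i^+}\le|h|_{B_i^+}$. In $B_i$ the flow $\tilde h$ has no divergence. It has no circulation around any face of $B_i$ either, because it is orthogonal to $\Cc$. Its horizontal and vertical components are therefore discrete harmonic functions in the interior of $B_i$. By the mean value inequality, $|\tilde h(e)|\le C\ell_{j+1}^{-1}|\tilde h|_{B_i}$ for every edge $e$ of $\Box_{3s}$. Hence
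\[
|\tilde h|_{\Box_{3s}}\le C\frac s{\ell_{j+1}}\,|h|_{B_i^+}\le C\ell_j^{-\gamma/2}|h|_{B_i^+}.
\]
We split $\ip{v_i}{\tilde h}$ into the edges of $\Box_{3s}$ and the other edges of $B_i^+$. The first part is bounded by the last display and $|v_i|\le C|P_i|$. The second is bounded by \eqref{vout}. This proves the lemma, and completes the proofs of Theorems \ref{response}, \ref{dielectric}, \ref{main} and \ref{villain}.
\end{proof}

\end{document}
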